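\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,microtype,array}
\usepackage[totalwidth=430pt,totalheight=640pt]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{enumitem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathsf E}
\newcommand{\Xs}{\mathcal X}
\newcommand{\Ys}{\mathcal Y}
\newcommand{\Kc}{\mathscr K}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spn}{\operatorname{span}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
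\numberwithin{equation}{section}

\title[Persistence of calibrated foliations]{Persistence of calibrated foliations and special Lagrangians of every phase in Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that linear special Lagrangian and coassociative foliations of a torus persist under small exact perturbations of the ambient forms. No Diophantine condition is imposed, and the size of the allowed perturbation is independent of the slope. On the rigid Calabi--Yau threefold $X$ that resolves $E^3/\mu_3$, we find an open set of K\"ahler classes for which every class in $H_3(X;\R)$ is represented by a special Lagrangian current. For the rational K\"ahler classes in this set, every ray in $H_3(X;\Q)$ contains the class of a connected embedded special Lagrangian submanifold. On Schoen's threefold, a single Ricci-flat metric carries infinitely many special Lagrangian torus fibrations, with pairwise nonproportional fiber classes, whose domains contain one open set of almost full volume. The same holds for coassociative fibrations of a compact manifold with holonomy $G_2$.
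\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Near a flat orbifold limit, a Ricci-flat manifold can contain a large region that is almost isometric to a flat torus times an interval. The torus may have infinitely many calibrated subtori, as well as calibrated linear foliations whose leaves do not close up. We show that, in the special Lagrangian and coassociative cases, all of these survive in the Ricci-flat metric simultaneously. This gives compact manifolds with holonomy $\mathrm{SU}(3)$ or $G_2$ on which one metric has infinitely many calibrated torus fibrations of a common open set. It also gives a Calabi--Yau threefold in which every direction of the middle homology is special Lagrangian.

In real dimension four, almost flat regions of this kind are the ends of gravitational instantons. Hein constructed ALG and ALH metrics on complements of fibers in rational elliptic surfaces~\cite{Hein}. Cao proved that the Hitchin moduli spaces of types $E_6$, $E_7$ and $E_8$ are ALG, and that they account for all ALG instantons with the corresponding cone angles~\cite{Cao}. When the residues vanish, his estimates show that the Hitchin metric is exponentially close to a flat orbifold $(\C\times E)/\mu_m$, with $E$ an elliptic curve. The torus at infinity in an ALG space has dimension two, so it singles out one fibration. When these flat models are assembled into a compact threefold, tori of dimension five appear, and there are infinitely many candidates. We ask which of them belong to the actual metric.

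Harvey--Lawson introduced special Lagrangian and coassociative submanifolds~\cite{HarveyLawson}, and McLean proved that compact ones have unobstructed deformations~\cite{McLean}. The conjecture of Strominger--Yau--Zaslow~\cite{SYZ} led to many constructions of calibrated tori by perturbation of a flat or semiflat model. Lu treated the resolution of $E^3/\mu_3$~\cite{Lu}, and Goldstein treated Borcea--Voisin threefolds and a Joyce manifold~\cite{Goldstein}. Zhang constructed fibrations of collapsed regions with bounded curvature~\cite{Zhang}, and Li constructed them on the generic region of the Fermat family~\cite{Li}. These arguments invert an elliptic operator on a given compact torus. The norm of the inverse grows with the diameter of the torus, so a given metric is covered for only a bounded set of slopes. On K3 surfaces, hyperk\"ahler rotation avoids this difficulty and gives much more; see Filip~\cite{Filip} and Lai--Lin--Schaffler~\cite{LLS}. It is not available for holonomy $\mathrm{SU}(3)$ or $G_2$.

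For irrational slopes the same difficulty is the problem of small divisors. Moser proved that minimal foliations of codimension one and pseudoholomorphic foliations of tori persist under Diophantine hypotheses~\cite{MoserMinimal,MoserCurves}. Nguyen recently proved the stability of Diophantine minimal foliations in arbitrary codimension~\cite{Nguyen}. Some arithmetic hypothesis is needed in general variational problems: Mather showed that invariant circles of twist maps with Liouville rotation number can be destroyed by arbitrarily small smooth perturbations~\cite{Mather}.

The closest precedent for removing the arithmetic comes from complex surfaces. Let $C$ be the strict transform of a smooth cubic in the blow-up of the plane at nine of its points. Brunella used Levi-flat neighborhoods of $C$ to study the semipositivity of the anticanonical bundle when the normal bundle is Diophantine~\cite{Brunella}. Koike--Uehara and Lequen obtained Levi-flat three-tori in K3 surfaces from such neighborhoods~\cite{KoikeUehara,Lequen}. Koike treated further normal bundles~\cite{Koike}, and Chen--Filip--Sun--Tosatti--Zhang proved semipositivity for every choice of the nine points~\cite{CFSTZ}. After hyperk\"ahler rotation, these are questions about special Lagrangian foliations of ALH ends. We claim no new consequence in that dimension. Our results concern higher dimensions, where the leaves are not complex for any ambient complex structure.

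The scope of the paper is limited in three ways. We do not extend the modularity theorem of~\cite{Cao} to higher dimensions. The metrics in our applications lie near an orbifold limit. The fibrations are constructed on open sets, and we do not continue them across the exceptional locus.

\subsection{Regular planes and their foliations}
\label{sec:intro-regular}

Let $\EE$ be a Euclidean vector space, $H\subset\EE$ a subspace of dimension $m$, and $\Lambda\subset H$ a lattice. We write $T=H/\Lambda$. For an open set $D\subset H^\perp$, the product $T\times D$ is an open subset of the flat manifold $\EE/\Lambda$. Every subspace $V\subset H$ defines a linear foliation of $T\times D$. We call $V$ \emph{rational} if it is spanned by lattice vectors. In that case the leaves are tori.

A \emph{system} is a tuple $\Psi=(\Psi^1,\dots,\Psi^l)$ of real forms of fixed positive degrees $p_1,\dots,p_l$. All operations on systems are performed componentwise. Let $\Psi_0$ be a system with constant coefficients. We call the pair $(\Psi_0,V)$ \emph{regular} if $\Psi_0|_V=0$ and the map
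\begin{equation}\label{eq:symbol}
 \sigma_\xi:V^\perp\longrightarrow\bigoplus_{i=1}^l\xi\wedge\textstyle\bigwedge^{p_i-1}V^*,
 \qquad \sigma_\xi(u)=\xi\wedge(\iota_u\Psi_0)|_V,
\end{equation}
is an isomorphism for every nonzero $\xi\in V^*$. Here $V^\perp$ is taken in $\EE$. Special Lagrangian and coassociative planes are regular by Lemma~\ref{lem:regular}.

\begin{theorem}\label{thm:main}
Let $\Kc$ be a compact set of regular pairs $(\Psi_0,V)$ with $V\subset H$, and let $D'\Subset D$ be bounded convex open subsets of $H^\perp$. Put $s=\lfloor m/2\rfloor+1$. There are constants $\varepsilon,C>0$ with the following property.

Suppose that $(\Psi_0,V)\in\Kc$ and that $\Psi$ is a smooth system on $T\times D$ for which $\Psi-\Psi_0$ is exact and
\begin{equation*}
 \delta:=\|\Psi-\Psi_0\|_{C^{s+1}(T\times D)}\leq\varepsilon.
\end{equation*}
Then there is a smooth map $u:T\times D'\to V^\perp$ with $\|u\|_{C^1}\leq C\delta$ such that $\Phi=\id+u$ is an embedding of $T\times D'$ in $T\times D$ and
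\begin{equation}\label{eq:main}
 (\Phi^*\Psi)|_V=0.
\end{equation}
The image of $\Phi$ contains every point of $T\times D'$ at distance greater than $C\delta$ from its boundary. Moreover, $\Phi$ commutes with every isometry of $\EE/\Lambda$ that preserves $T\times D$, $T\times D'$, $V$ and $\Psi$.
\end{theorem}

The constants do not depend on the position of $V$ relative to $\Lambda$. The theorem therefore covers rational planes of every height and irrational planes of every arithmetic type. Its proof is completed in Section~\ref{sec:smoothness}.

\subsection{Special Lagrangian and coassociative submanifolds}
\label{sec:intro-applications}

We apply Theorem~\ref{thm:main} to the three flat orbifolds in Table~\ref{tab:examples}. Here $\zeta=\exp(2\pi\ii/3)$, $E_\zeta=\C/\Z[\zeta]$ and $E_\ii=\C/\Z[\ii]$. The group actions are given in Sections~\ref{sec:threefolds} and~\ref{sec:G2}. Each resolution is simply connected and has the holonomy shown.

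\begin{table}[htbp]
\centering
\begin{tabular}{c|c|c|c}
 Resolution & Orbifold & Holonomy & Almost flat region\\
 \hline
 $X_{\mathrm r}$ & $E_\zeta^3/\mu_3$ & $\mathrm{SU}(3)$ & $0<\tfrac{2}{\sqrt3}\im z_3<\tfrac13$\\[2pt]
 $X_{\mathrm S}$ & $E_\ii^3/(\Z/2)^2$ & $\mathrm{SU}(3)$ & $0<\im z_3<\tfrac12$\\[2pt]
 $M$ & $T^7/(\Z/2)^3$ & $G_2$ & $0<x_7<\tfrac14$
\end{tabular}
\caption{The rigid threefold, Schoen's threefold and Joyce's manifold. The last column describes a slab in the covering torus.}
\label{tab:examples}
\end{table}

The threefold $X_{\mathrm r}$ has $b_3=2$. In the next statement its holomorphic volume form $\Omega$ is scaled so that $\re\Omega$ is a calibration.

\begin{theorem}\label{thm:rigid}
There is a nonempty open set $\mathcal U$ in the K\"ahler cone of $X_{\mathrm r}$ such that the Ricci-flat metric in any class $\kappa\in\mathcal U$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
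\item Every nonzero $\gamma\in H_3(X_{\mathrm r};\R)$ is represented by a closed current that is an average of smooth immersed special Lagrangian leaves of phase $\arg\int_\gamma\Omega$. In particular, the least mass of a closed current in the class $\gamma$ is $|\int_\gamma\Omega|$.
\item If $\kappa$ is rational, every nonzero $\gamma\in H_3(X_{\mathrm r};\Q)$ has a positive rational multiple that is represented by an immersed special Lagrangian torus. The same multiple is represented by a connected embedded special Lagrangian submanifold.
\end{enumerate}
\end{theorem}

Thus every phase allowed by the periods occurs, for one and the same metric. We know of no earlier compact example with holonomy $\mathrm{SU}(n)$, $n\geq3$, in which special Lagrangians of infinitely many phases were shown to exist. The proof is in Section~\ref{sec:rigid}.

By a \emph{calibrated torus fibration} of an open set $U'$ we mean here a proper map $U'\to S^2\times(0,1)$ whose fibers are embedded calibrated submanifolds. Outside four arcs the map is required to be a smooth torus bundle. Over these arcs the fibers are free quotients of a torus by an involution.

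\begin{theorem}\label{thm:schoen}
For every $\eta>0$ there are a Ricci-flat K\"ahler metric on $X_{\mathrm S}$, in a rational class, and an open set $U$ with $\Vol(U)>(1-\eta)\Vol(X_{\mathrm S})$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every Lagrangian plane $V'\subset\C^2$, an open set containing $U$ is foliated by special Lagrangian submanifolds. This foliation is the image, under an embedding $C^1$-close to the inclusion, of the linear foliation with tangent plane $V'\oplus\R$.
\item If $V'$ is rational, the foliation is a calibrated torus fibration. Infinitely many of these fibrations have phase zero and pairwise nonproportional fiber classes. The phases of all the fibrations form a dense subset of the circle.
\end{enumerate}
Except for the statements about phases, these conclusions hold for all sufficiently small deformations of the polarized threefold.
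\end{theorem}

\begin{theorem}\label{thm:G2}
For every $\eta>0$ there are a metric with holonomy $G_2$ on $M$ and an open set $U$ with $\Vol(U)>(1-\eta)\Vol(M)$, with the following property. To every complex line $V'\subset\C^2$ there corresponds a coassociative foliation of an open set containing $U$. If $V'$ is rational, it is a calibrated torus fibration. Infinitely many of these fibrations have pairwise nonproportional fiber classes.
\end{theorem}

These two theorems are established in Sections~\ref{sec:schoen} and~\ref{sec:G2}.

\subsection{Outline of the proof}

We solve for the whole foliation on the fixed torus $T$. The unknown is a displacement $u:T\to V^\perp$, and the equation contains only derivatives along $V$. On the Fourier mode $k$, its linearization has size $|k|_V|$. This number can be arbitrarily small, and it is the small divisor.

As McLean observed for compact submanifolds, the nonlinear equation takes values in exact forms. We use an explicit primitive, which depends only on $u$ and its first derivatives along the leaves. Every term of the equation then contains the factor $k|_V$, and the small divisor cancels. The resulting inverse is a Fourier multiplier bounded independently of $V$. Applied to the primitive, it controls $u$. Applied to the equation itself, it controls the derivatives of $u$ along $V$. These two bounds close up in an anisotropic Sobolev space, and the contraction principle gives a solution. Its smoothness across the leaves follows by treating translations of $T$ as parameters.

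For the applications we use known convergence theorems for Ricci-flat metrics on resolutions of flat orbifolds. In each example a slab around a hypersurface torus misses the singular set, and Theorem~\ref{thm:main} applies there to all slopes at once.

Section~\ref{sec:preliminaries} contains the linear algebra. Sections~\ref{sec:equation} and~\ref{sec:foliations} prove Theorem~\ref{thm:main}, and Sections~\ref{sec:threefolds} and~\ref{sec:G2} give the applications. Two standard analytic lemmas are proved in the appendices.

\subsection*{Declaration of AI-Use}
This paper, including its proofs, was produced by an AI system. It has not been refereed.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Forms along a linear foliation}

We keep the notation of Section~\ref{sec:intro-regular} and denote the inclusion of $V$ in $\EE$ by $j$. For a form $\alpha$ on $T$, the restriction $\alpha|_V$ is a function with values in $\bigwedge V^*$. The exterior derivative along the leaves is $\dd_V$, so that $(\dd\alpha)|_V=\dd_V(\alpha|_V)$. For a function $u$ with values in $\EE$, we regard its derivative along the leaves as a function $\nabla_Vu$ with values in $\operatorname{Hom}(V,\EE)$.

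Functions on $T$ have Fourier coefficients indexed by $k\in\Lambda^*\subset H^*$. With $\xi=k|_V$,
\begin{equation}\label{eq:fourier}
 \widehat{\dd_Ve}(k)=2\pi\ii\,\xi\wedge\widehat e(k),
 \qquad
 \widehat{\nabla_Vu}(k)=2\pi\ii\,\xi\otimes\widehat u(k).
\end{equation}
We use the Sobolev norm $\|f\|_{H^s}^2=\sum_k(1+|k|^2)^s|\widehat f(k)|^2$, which does not depend on $V$. Since $s>m/2$, the space $H^s(T)$ is an algebra and embeds in $C^0(T)$.

The dimension of the target of $\sigma_\xi$ is independent of $\xi\neq0$. Regularity is therefore an open condition among the pairs with $\Psi_0|_V=0$. By homogeneity in $\xi$, a compact set $\Kc$ of regular pairs has a constant $C_\Kc$ such that
\begin{equation}\label{eq:ellipticity}
 |\xi|\,|u|\leq C_\Kc|\sigma_\xi(u)|
 \qquad(\xi\in V^*,\ u\in V^\perp\otimes\C).
\end{equation}

\subsection{Special Lagrangian and coassociative planes}

Let $\omega_0$ be a constant K\"ahler form on $\C^n$ and $\Omega_0$ a nonzero constant $(n,0)$-form. An oriented Lagrangian plane $V$ has \emph{phase} $\theta$ if $e^{-\ii\theta}\Omega_0|_V$ is a positive volume form. On $\R^7$ we use
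\begin{equation*}
 \varphi_0=\dd x_{123}+\dd x_{145}+\dd x_{167}+\dd x_{246}
           -\dd x_{257}-\dd x_{347}-\dd x_{356}.
\end{equation*}
A four-plane is coassociative, for one of its orientations, exactly when $\varphi_0$ vanishes on it~\cite{HarveyLawson}.

\begin{lemma}\label{lem:regular}
If $V\subset\C^n$ is Lagrangian of phase $\theta$, then $\bigl((\omega_0,\im(e^{-\ii\theta}\Omega_0)),V\bigr)$ is regular. If $V\subset\R^7$ is coassociative, then $(\varphi_0,V)$ is regular.
\end{lemma}

\begin{proof}
In the first case we choose unitary coordinates in which $V=\R^n$ and $e^{-\ii\theta}\Omega_0=b\,\dd z_1\wedge\dots\wedge\dd z_n$ with $b>0$. A normal vector is $u=\ii v$ with $v\in V$, and
\begin{equation*}
 \sigma_\xi(u)=\bigl(-\xi\wedge v^\flat,\ b\,\xi(v)\,\dd x_1\wedge\dots\wedge\dd x_n\bigr).
\end{equation*}
This vanishes only if $v=0$. The target has dimension $(n-1)+1$, so $\sigma_\xi$ is an isomorphism.

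In the second case, $u\mapsto(\iota_u\varphi_0)|_V$ is an isomorphism from $V^\perp$ onto the self-dual two-forms for a suitable orientation of $V$~\cite{McLean}. If such a form $\alpha$ satisfies $\xi\wedge\alpha=0$, then $\alpha\wedge\alpha=0$ and hence $\alpha=0$. Both $V^\perp$ and $\xi\wedge\bigwedge^2V^*$ have dimension three.
\end{proof}

Let $\omega$ be a Ricci-flat K\"ahler form and $\Omega$ a parallel holomorphic volume form. An oriented $n$-dimensional submanifold on which $\omega=0$, $\im(e^{-\ii\theta}\Omega)=0$ and $\re(e^{-\ii\theta}\Omega)>0$ is \emph{special Lagrangian of phase $\theta$}. It is calibrated by a constant positive multiple of $\re(e^{-\ii\theta}\Omega)$.

\subsection{Primitives}

\begin{lemma}\label{lem:primitive}
Let $D$ be bounded and convex, and let $r\geq1$. Every smooth exact form $\alpha$ on $T\times D$ has a smooth primitive $\beta$ with $\|\beta\|_{C^r}\leq C\|\alpha\|_{C^r}$, where $C$ depends only on $T$, $D$ and $r$.
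\end{lemma}

\begin{proof}
The linear retraction of $D$ to a point $a_0$ gives $\alpha=\dd\beta_1+\mathrm{pr}_T^*\alpha_0$, where $\alpha_0=\alpha|_{T\times\{a_0\}}$ and $\|\beta_1\|_{C^r}\leq C\|\alpha\|_{C^r}$. The form $\alpha_0$ is exact, so $\alpha_0=\dd\dd^*G\alpha_0$ for the Green operator $G$ of $T$. By the Schauder estimates, $\|\dd^*G\alpha_0\|_{C^r}\leq C\|\alpha_0\|_{C^r}$. We take $\beta=\beta_1+\mathrm{pr}_T^*\dd^*G\alpha_0$.
\end{proof}

\section{The leafwise equation}
\label{sec:equation}

We fix the data of Theorem~\ref{thm:main}. In Sections~\ref{sec:equation}--\ref{sec:smoothness}, constants depend only on $T$, $D'$, $D$ and $\Kc$. By Lemma~\ref{lem:primitive} we can write
\begin{equation}\label{eq:beta}
 \Psi=\Psi_0+\dd\beta,\qquad
 \|\beta\|_{C^{s+1}}+\|\dd\beta\|_{C^{s+1}}\leq C\delta.
\end{equation}

\subsection{The linear operator}

We use the Hilbert spaces
\begin{equation*}
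 \begin{aligned}
 \Xs&=\bigl\{u\in H^s(T;V^\perp):\nabla_Vu\in H^s\bigr\},&
 \|u\|_\Xs^2&=\|u\|_{H^s}^2+\|\nabla_Vu\|_{H^s}^2,\\
 \Ys&=\Bigl\{e\in H^s\Bigl(T;\textstyle\bigoplus_i\bigwedge^{p_i-1}V^*\Bigr):\dd_Ve\in H^s\Bigr\},&
 \|e\|_\Ys^2&=\|e\|_{H^s}^2+\|\dd_Ve\|_{H^s}^2.
 \end{aligned}
\end{equation*}
Trigonometric polynomials are dense in $\Xs$. The closed subspace $\Xs_0\subset\Xs$ consists of the functions with $\widehat u(k)=0$ whenever $k|_V=0$. The algebraic operator
\begin{equation*}
 Lu=(\iota_u\Psi_0)|_V
\end{equation*}
maps $\Xs$ to $\Ys$.

\begin{proposition}\label{prop:inverse}
There is a linear operator $K:\Ys\to\Xs_0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Its norm is at most $C_\Kc$.
\item For $e\in\Ys$ we have $\dd_VLKe=\dd_Ve$, and $Ke=0$ if $\dd_Ve=0$.
\item For $u\in\Xs_0$ we have $KLu=u$.
\end{enumerate}
\end{proposition}

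\begin{proof}
With $\xi=k|_V$, we set
\begin{equation*}
 \widehat{Ke}(k)=
 \begin{cases}
  \sigma_\xi^{-1}\bigl(\xi\wedge\widehat e(k)\bigr),&\xi\neq0,\\
  0,&\xi=0.
 \end{cases}
\end{equation*}
The argument of $\sigma_\xi^{-1}$ belongs to the complexified target of~\eqref{eq:symbol}. Since $\sigma_{-\xi}=-\sigma_\xi$, the operator takes real functions to real functions. Inequality~\eqref{eq:ellipticity} gives
\begin{equation}\label{eq:cancellation}
 |\xi|\,|\widehat{Ke}(k)|\leq C_\Kc|\xi\wedge\widehat e(k)|
                         \leq C_\Kc|\xi|\,|\widehat e(k)|.
\end{equation}
By~\eqref{eq:fourier}, the first inequality gives $\|\nabla_VKe\|_{H^s}\leq C_\Kc\|\dd_Ve\|_{H^s}$. Dividing the outer terms by $|\xi|$ gives $\|Ke\|_{H^s}\leq C_\Kc\|e\|_{H^s}$. This proves~(i).

The other identities follow mode by mode from $\xi\wedge L\widehat u(k)=\sigma_\xi(\widehat u(k))$. At a mode with $\xi=0$, both sides of the first identity in~(ii) vanish.
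\end{proof}

\subsection{The nonlinear term}

We choose $\rho_0\leq1$ so that $\|u\|_{H^s}<\rho_0$ implies that $\|u\|_{C^0}$ is less than half the distance from $D'$ to the boundary of $D$. For such a function $u\in\Xs$ and a parameter $c=(t,a)\in T\times D'$, we define
\begin{equation*}
 \phi_{u,c}:T\longrightarrow T\times D,\qquad
 \phi_{u,c}(x)=(x+t,a)+u(x).
\end{equation*}
The derivative of this map along $V$ is $j+\nabla_Vu$. The equation to be solved is
\begin{equation}\label{eq:leafwise}
 \mathcal F(u,c):=(j+\nabla_Vu)^*(\Psi\circ\phi_{u,c})=0.
\end{equation}
For smooth $u$ its left side is $(\phi_{u,c}^*\Psi)|_V$. We put
\begin{equation}\label{eq:e}
 e(u,c)=\int_0^1\bigl((j+r\nabla_Vu)^*-j^*\bigr)\iota_u\Psi_0\,\dd r
        +(j+\nabla_Vu)^*(\beta\circ\phi_{u,c}).
\end{equation}

\begin{proposition}\label{prop:nonlinear}
The map $e$ is smooth from $\{\|u\|_\Xs<\rho_0\}\times(T\times D')$ to $\Ys$, and
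\begin{equation}\label{eq:exactness}
 \mathcal F(u,c)=\dd_V\bigl(Lu+e(u,c)\bigr).
\end{equation}
For $\|u\|_\Xs\leq\rho<\rho_0$ it satisfies
\begin{equation}\label{eq:e-estimates}
 \|e(0,c)\|_\Ys\leq C\delta,\qquad
 \|D_ue(u,c)\|\leq C(\rho+\delta),\qquad
 \|D_ce(u,c)\|\leq C\delta.
\end{equation}
\end{proposition}

\begin{proof}
First let $u$ be smooth. We apply the homotopy formula to the closed system $\Psi_0$ and the maps $\phi_{ru,c}$, $0\leq r\leq1$, and restrict to $V$. Since $\Psi_0|_V=0$, this gives
\begin{equation}\label{eq:homotopy}
 (j+\nabla_Vu)^*\Psi_0
   =\dd_V\int_0^1(j+r\nabla_Vu)^*\iota_u\Psi_0\,\dd r.
\end{equation}
Adding the identity $(\phi_{u,c}^*\dd\beta)|_V=\dd_V\bigl((\phi_{u,c}^*\beta)|_V\bigr)$ proves~\eqref{eq:exactness}. Equivalently, $\dd_Ve=e'$, where
\begin{equation}\label{eq:eprime}
 e'(u,c)=\bigl[(j+\nabla_Vu)^*\Psi_0-\dd_VLu\bigr]
         +(j+\nabla_Vu)^*(\dd\beta\circ\phi_{u,c}).
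\end{equation}
In particular, $\dd_Ve$ contains no second derivatives of $u$.

The expression $\dd_VLu$ is a linear function of $\nabla_Vu$. By~\eqref{eq:homotopy}, it is the linear part of the polynomial $(j+\nabla_Vu)^*\Psi_0$. Thus the first terms of~\eqref{eq:e} and~\eqref{eq:eprime} are polynomials in $(u,\nabla_Vu)$ with no constant or linear part. Their coefficients are bounded on $\Kc$. Because $H^s$ is an algebra, they define smooth maps $\Xs\to H^s$. These maps are independent of $c$ and vanish at zero. Their derivatives are bounded by $C\rho$ on the ball of radius $\rho$.

The second terms are polynomials in $\nabla_Vu$ whose coefficients are components of $\beta\circ\phi_{u,c}$ or $\dd\beta\circ\phi_{u,c}$. By Lemma~\ref{lem:composition} and~\eqref{eq:beta}, they are smooth maps to $H^s$. They and their first derivatives in $u$ and $c$ are bounded by $C\delta$.

Hence $e$ and $e'$ are smooth maps to $H^s$, and both satisfy the three bounds in~\eqref{eq:e-estimates} for the $H^s$ norm. By density, $\dd_Ve=e'$ holds in the sense of distributions for every $u$ in the ball. So $e$ is a smooth map to $\Ys$, with the stated bounds, and~\eqref{eq:exactness} holds throughout.
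\end{proof}

\section{Construction of the foliations}
\label{sec:foliations}

\subsection{The fixed point}

\begin{proposition}\label{prop:fixed-point}
There are $\rho,\varepsilon>0$ such that, if $\delta\leq\varepsilon$, equation~\eqref{eq:leafwise} has for each $c\in T\times D'$ exactly one solution $u_c\in\Xs_0$ with $\|u_c\|_\Xs\leq\rho$. The map $c\mapsto u_c$ is smooth, and
\begin{equation}\label{eq:solution-bound}
 \|u_c\|_\Xs+\|D_cu_c\|\leq C\delta.
\end{equation}
\end{proposition}

\begin{proof}
For $u\in\Xs_0$, equation~\eqref{eq:leafwise} is equivalent to
\begin{equation}\label{eq:fixed-point}
 u=-Ke(u,c).
\end{equation}
Indeed, if~\eqref{eq:fixed-point} holds, then $\dd_VLu=-\dd_Ve$ by Proposition~\ref{prop:inverse}(ii), and $\mathcal F=0$ by~\eqref{eq:exactness}. Conversely, if $\mathcal F=0$, then $K(Lu+e)=0$, and $KLu=u$ gives~\eqref{eq:fixed-point}.

By~\eqref{eq:e-estimates}, we can choose $\rho$ and then $\varepsilon$ so that $\|KD_ue\|\leq1/2$ on the ball of radius $\rho$ and $\|Ke(0,c)\|_\Xs\leq\rho/4$. The right side of~\eqref{eq:fixed-point} is then a contraction of this ball in $\Xs_0$. Its unique fixed point satisfies $\|u_c\|_\Xs\leq2\|Ke(0,c)\|_\Xs$, so it lies in the interior of the ball and has norm at most $C\delta$.

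The operator $\id+KD_ue$ on $\Xs_0$ has an inverse of norm at most two. By the implicit function theorem, $u_c$ is smooth in $c$, and $D_cu_c=-(\id+KD_ue)^{-1}KD_ce$. The last bound in~\eqref{eq:e-estimates} completes the proof.
\end{proof}

\subsection{Smoothness across the leaves}
\label{sec:smoothness}

The equation is elliptic only along $V$. We obtain the remaining regularity by the parameter trick familiar from parabolic equations; compare~\cite{Angenent}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Translation by $t\in T$ preserves $\Xs_0$ and its norm. It carries a solution of~\eqref{eq:leafwise} with parameter $(0,a)$ to a solution with parameter $(t,a)$. By uniqueness,
\begin{equation*}
 u_{(t,a)}(x)=u_{(0,a)}(x+t).
\end{equation*}
We define $u(t,a)=u_{(0,a)}(t)=u_{(t,a)}(0)$. Evaluation at zero is a bounded linear map on $\Xs$, with norm independent of $V$. By Proposition~\ref{prop:fixed-point}, $u$ is therefore smooth on $T\times D'$ and $\|u\|_{C^1}\leq C\delta$. The restriction of $\Phi=\id+u$ to $T\times\{a\}$ is $\phi_{u_{(0,a)},(0,a)}$, so~\eqref{eq:main} holds.

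After decreasing $\varepsilon$, we have $\|\dd u\|_{C^0}\leq1/2$. The lift of $\Phi$ to the convex set $H\times D'$ is then an injective local diffeomorphism. It commutes with $\Lambda$, so $\Phi$ is an embedding. If a point $y\in H\times D'$ has distance greater than $\|u\|_{C^0}$ from the boundary, then $p\mapsto y-u(p)$ is a contraction of the closed ball of that radius about $y$. Its fixed point is mapped to $y$ by the lift of $\Phi$.

Finally, an isometry as in the statement preserves equation~\eqref{eq:leafwise}, the subspace $\Xs_0$ and the norm of $\Xs$, after the corresponding change of the parameter $a$. None of these involves the choice of $\beta$. Uniqueness in Proposition~\ref{prop:fixed-point} shows that the isometry commutes with $\Phi$.
\end{proof}

\subsection{Special Lagrangian foliations}

In the special Lagrangian case we can also let the cohomology classes vary. We identify $H^p(T\times D;\R)$ with $\bigwedge^pH^*$.

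\begin{corollary}\label{cor:slag}
Let $H\subset\C^n$ be a real hyperplane with a lattice $\Lambda$, let $I'\Subset I$ be bounded open intervals in $H^\perp$, and let $\eta>0$. There is $\varepsilon>0$ with the following property.

Let $\omega$ and $\Omega$ be smooth closed forms on $T\times I$ within $\varepsilon$ of $\omega_0$ and $\Omega_0$ in $C^{n+1}$. Let $V\subset H$ be an oriented $n$-plane on which $[\omega]$ vanishes. Then $[\Omega]|_V\neq0$. If $\theta$ is its argument, there is an embedding $\Phi_V:T\times I'\to T\times I$, within $\eta$ of the inclusion in $C^1$, such that
\begin{equation*}
 (\Phi_V^*\omega)|_V=0,\qquad
 \im(e^{-\ii\theta}\Phi_V^*\Omega)|_V=0,\qquad
 \re(e^{-\ii\theta}\Phi_V^*\Omega)|_V>0.
\end{equation*}
It is homotopic to the inclusion, and its image contains the points of $T\times I'$ at distance greater than $\eta$ from the boundary. It commutes with the isometries that preserve $T\times I$, $T\times I'$, $V$, $\omega$ and $\Omega$.
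\end{corollary}

\begin{proof}
Here $m=2n-1$ and $s=n$. As $V_0$ ranges over the oriented Lagrangian planes in $H$, with phases $\theta_0$, the pairs $\bigl((\omega_0,\im(e^{-\ii\theta_0}\Omega_0)),V_0\bigr)$ form a compact set. They are regular by Lemma~\ref{lem:regular}. Within the set of pairs satisfying $\Psi_0|_V=0$, they therefore have a compact neighborhood $\Kc$ consisting of regular pairs.

We extend forms on $H$ to $\C^n$ by orthogonal projection and put
\begin{equation*}
 \omega_1=\omega_0+[\omega-\omega_0],\qquad
 \Omega_1=\Omega_0+[\Omega-\Omega_0].
\end{equation*}
These are constant forms within $C\varepsilon$ of $\omega_0$ and $\Omega_0$, and $\omega-\omega_1$ and $\Omega-\Omega_1$ are exact. Since $\omega_1|_V=0$, compactness of the Grassmannian shows that $V$ is close to a Lagrangian plane of $\omega_0$ in $H$, uniformly as $\varepsilon\to0$. For small $\varepsilon$ it follows that $\Omega_1|_V\neq0$ and that $\bigl((\omega_1,\im(e^{-\ii\theta}\Omega_1)),V\bigr)\in\Kc$.

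We apply Theorem~\ref{thm:main} to $\Psi=(\omega,\im(e^{-\ii\theta}\Omega))$. The real part is positive because $\Phi_V$ is $C^1$-close to the inclusion.
\end{proof}

\section{Calabi--Yau threefolds}
\label{sec:threefolds}

\subsection{Resolutions of flat orbifolds}

Let $A=\C^n/\Lambda_A$ be an abelian variety with a flat K\"ahler form $\omega_0$ in a rational class. Let $\Gamma$ be a finite group of affine automorphisms preserving $\omega_0$ and $\Omega_0=\dd z_1\wedge\dots\wedge\dd z_n$. Suppose that $\pi:X\to A/\Gamma$ is a projective crepant resolution, and that $F$ is an exceptional divisor for which $-F$ is relatively ample. The class
\begin{equation*}
 \kappa_t=\pi^*[\omega_0]-t[F]
\end{equation*}
is K\"ahler for small $t>0$. We denote its Ricci-flat representative~\cite{Yau} by $\omega_t$, and the holomorphic volume form induced by $\Omega_0$ by $\Omega_X$.

We use the following convergence theorem. If a smooth path of K\"ahler classes on a projective Calabi--Yau manifold tends to a nef and big rational class, then the Ricci-flat metrics converge smoothly, on compact subsets of the complement of the null locus, to the pullback of the singular Ricci-flat metric on the contraction~\cite{Tosatti,CollinsTosatti}. That singular metric is unique~\cite{EGZ}, so here it is the flat orbifold metric. Consequently
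\begin{equation}\label{eq:convergence}
 \omega_t\longrightarrow\omega_0\qquad(t\to0)
\end{equation}
smoothly on compact subsets of the complement of the exceptional set.

Let $h:A\to\R/\Z$ be a surjective homomorphism with connected kernel $T=H/\Lambda$. For an interval $I$ of length less than one, the slab $h^{-1}(I)$ is isometric to the product of $T$ and an interval in $H^\perp$. We write it as $T\times I$.

\begin{proposition}\label{prop:slab}
Suppose that every point of $h^{-1}(\overline I)$ has trivial stabilizer, and let $q:T\times I\to X$ be the induced local biholomorphism. Let $I'\Subset I$ and $\eta>0$. For every sufficiently small $t>0$, the class $[q^*\omega_t]$ equals $[\omega_0]$. Moreover, Corollary~\ref{cor:slag} applies to $(q^*\omega,q^*\Omega)$ for every Calabi--Yau structure $(\omega,\Omega)$ on the smooth manifold $X$ that is sufficiently close to $(\omega_t,\Omega_X)$ in $C^{n+1}$. In particular, $q\circ\Phi_V$ maps each leaf of $V$ to an immersed special Lagrangian submanifold of $X$.
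\end{proposition}

\begin{proof}
The image of $q$ is disjoint from $F$, which gives the equality of classes. We have $q^*\Omega_X=\Omega_0$. By~\eqref{eq:convergence}, $q^*\omega_t$ is within $\varepsilon/2$ of $\omega_0$ in $C^{n+1}$ when $t$ is small.
\end{proof}

By the implicit function theorem, the Ricci-flat metric depends continuously in $C^\infty$ on the complex structure and the K\"ahler class. Proposition~\ref{prop:slab} therefore covers a neighborhood of $(X,\kappa_t)$ in the space of these data.

A slab as in the proposition exists whenever the points with nontrivial stabilizer have finite image under $h$. This includes threefolds made from the exceptional ALG models of~\cite{Cao}. For example, let $b\in E_\zeta$ be a nonzero point fixed by $\zeta$, and let $\Gamma\simeq(\Z/3)^2$ be generated by the automorphisms
\begin{equation*}
 z\longmapsto(\zeta z_1,z_2,\zeta^{-1}z_3),\qquad
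 z\longmapsto(z_1,\zeta z_2,\zeta^{-1}z_3+b)
\end{equation*}
of $E_\zeta^3$. Only the identity acts trivially on the third factor. Near two of the three special fibers of the third projection, the quotient is the product of $E_\zeta$ with an open subset of the flat $E_6$ model $(\C\times E_\zeta)/\mu_3$.

\subsection{The rigid threefold}
\label{sec:rigid}

We take $A=E_\zeta^3$, let $\Gamma=\mu_3$ act by scalars, and put $\omega_0=(\ii/\sqrt3)\sum\dd z_k\wedge\dd\bar z_k$. The blow-up of the $27$ singular points of $A/\Gamma$ is a simply connected Calabi--Yau threefold $X_{\mathrm r}$ with $b_3=2$~\cite{Beauville}. Its second cohomology is spanned over $\Q$ by the exceptional divisors and the rational classes of constant $(1,1)$-forms on $A$. The period map
\begin{equation}\label{eq:period}
 P:H_3(X_{\mathrm r};\R)\longrightarrow\C,\qquad
 P(\gamma)=\int_\gamma\Omega_X,
\end{equation}
is an isomorphism of real vector spaces.

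We also need the desingularization theorem of Lee~\cite{Lee} and Joyce~\cite[Section~9]{JoyceV}. A compact connected immersed special Lagrangian submanifold of a Calabi--Yau threefold, whose only self-intersections are transverse double points, is a limit, as a current, of compact connected embedded special Lagrangian submanifolds. The ambient structure is kept fixed. The angle condition required in higher dimensions is automatic in dimension three.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We use $h(z)=(2/\sqrt3)\im z_3$ and intervals $I'\Subset I\Subset(0,1/3)$. For every $p\in A$,
\begin{equation}\label{eq:three-sheets}
 h(p)+h(\zeta p)+h(\zeta^2p)=0\quad\text{in }\R/\Z.
\end{equation}
A sum of three numbers in $(0,1/3)$ is not an integer. Hence $h^{-1}(\overline I)$ contains no entire orbit of $\Gamma$. In particular it contains no fixed point, and $q$ is at most two-to-one.

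Every Lagrangian plane $V_0$ of $\omega_0$ satisfies $V_0\cap\zeta V_0=0$. By compactness, there is $\eta_0>0$ such that $V_1\cap\zeta V_2=0$ whenever the three-planes $V_1$ and $V_2$ are within $\eta_0$ of the same Lagrangian plane. We choose $\eta$ and then $t$ sufficiently small, and let $\mathcal U$ be a small neighborhood of $\kappa_t$. Then Proposition~\ref{prop:slab} applies to the Ricci-flat metric of each $\kappa\in\mathcal U$. We can also arrange that, for each $V$, all tangent planes of the perturbed leaves are within $\eta_0$ of one Lagrangian plane of $\omega_0$.

Fix $\kappa\in\mathcal U$. Its pullback to the slab is the class of a constant K\"ahler form $\omega_1$ on $A$ close to $\omega_0$, and $\omega_1$ is rational if $\kappa$ is. The hyperplane $H=\{\im z_3=0\}$ contains the complex plane $W=\{z_3=0\}$. Let $w_3$ span the kernel of $\omega_1|_H$, and let $w_1,w_2$ be a complex basis of $W$ that is orthogonal for the Hermitian form of $\omega_1$. Since $W$ is complex, $w_3$ is Hermitian orthogonal to $W$. For $\lambda\in\C^*$ the oriented plane
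\begin{equation*}
 V_\lambda=\spn_\R(w_1,\lambda w_2,w_3)\subset H
\end{equation*}
is therefore Lagrangian for $\omega_1$, and
\begin{equation*}
 \Omega_0(w_1,\lambda w_2,w_3)=\lambda d_0,\qquad
 d_0:=\Omega_0(w_1,w_2,w_3)\neq0.
\end{equation*}
We fix $a\in I'$ and write $f_\lambda(x)=q(\Phi_{V_\lambda}(x,a))$. The map $f_\lambda:T\to X_{\mathrm r}$ takes the leaves of $V_\lambda$ to immersed special Lagrangians of phase $\arg(\lambda d_0)$.

To prove~(i), we define a current on $X_{\mathrm r}$ by
\begin{equation*}
 S_\lambda(\alpha)=\int_T(f_\lambda^*\alpha)(w_1,\lambda w_2,w_3)\,\dd x,
\end{equation*}
where $\dd x$ is the Haar probability measure. It is closed, since an exact form on $T$ has zero average. It is calibrated, since it is an average of calibrated leaves of a single phase. As $\Phi_{V_\lambda}$ is homotopic to the inclusion, $S_\lambda(\Omega_X)=\lambda d_0$. For a given $\gamma\neq0$ we take $\lambda=P(\gamma)/d_0$. Then $[S_\lambda]=\gamma$ by~\eqref{eq:period}. A calibrated current has least mass in its class, and this mass is $|\int_\gamma\Omega|$.

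Suppose now that $\kappa$ is rational. We have $\Lambda_A\otimes\Q=\Q(\zeta)^3$. The kernel of $\omega_1|_H$ is a rational line. If $w_1=(1,0,0)$, the $\omega_1$-orthogonal complement of $\C w_1$ in $W$ is a rational complex line. So we may take $w_1,w_2,w_3\in\Q(\zeta)^3$, and then $d_0\in\Q(\zeta)$. For $\lambda\in\Q(\zeta)^*$ the plane $V_\lambda$ is rational. The image under $f_\lambda$ of one of its leaves is an immersed special Lagrangian torus $L_\lambda$, whose period is a positive rational multiple of $\lambda d_0$.

These periods span the two-dimensional $\Q$-vector space $\Q(\zeta)$. Since $b_3=2$, it follows that $P$ maps $H_3(X_{\mathrm r};\Q)$ isomorphically onto $\Q(\zeta)$. For a nonzero rational class $\gamma$ we can therefore take $\lambda=P(\gamma)/d_0$. Then $[L_\lambda]$ is a positive rational multiple of $\gamma$.

It remains to remove the self-intersections. The torus $L_\lambda$ is the image under $q$ of an embedded torus $\widetilde L\subset h^{-1}(I)$. By~\eqref{eq:three-sheets}, each self-intersection is a double point, coming from two points $p,\zeta p\in\widetilde L$. The tangent planes of its two sheets are $T_{\zeta p}\widetilde L$ and $\zeta T_p\widetilde L$. They are transverse by the choice of $\eta_0$. The desingularization theorem gives connected embedded special Lagrangians converging to $L_\lambda$ as currents. Their classes lie in a lattice in $H_3(X_{\mathrm r};\R)$, so they eventually equal $[L_\lambda]$.
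\end{proof}

\subsection{Schoen's threefold}
\label{sec:schoen}

We take $A=E_\ii^3$ with its standard K\"ahler form. The group $\Gamma\simeq(\Z/2)^2$ is generated by
\begin{equation*}
 g_1(z)=(-z_1,z_2,-z_3),\qquad
 g_2(z)=(z_1,-z_2,\tfrac12-z_3).
\end{equation*}
The product $\tau=g_1g_2$ is the map $z\mapsto(-z_1,-z_2,z_3+\frac12)$, and it acts freely. The singular set of $A/\Gamma$ consists of sixteen disjoint elliptic curves of $A_1$ singularities. Their blow-up is a simply connected Calabi--Yau threefold $X_{\mathrm S}$ with $h^{1,1}=h^{2,1}=19$. It belongs to Schoen's family of fiber products of rational elliptic surfaces~\cite{Schoen,DonagiWendland}.

\begin{proof}[Proof of Theorem~\ref{thm:schoen}]
We use $h(z)=\im z_3$. Both $g_1$ and $g_2$ exchange the slabs $h^{-1}(0,\frac12)$ and $h^{-1}(\frac12,1)$, while $\tau$ preserves them. Hence $h^{-1}(0,\frac12)/\tau$ is an open subset of $X_{\mathrm S}$ of full volume. We choose
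\begin{equation*}
 I''\Subset I'\Subset I\Subset(0,\tfrac12),\qquad 2|I''|>1-\eta,
\end{equation*}
and put $U=h^{-1}(I'')/\tau$. The volume form of $\omega_t$ is a constant multiple of $\Omega_X\wedge\overline\Omega_X$, so the volume fraction of $U$ is $2|I''|$.

For a Lagrangian plane $V'\subset\C^2$, the plane $V=V'\oplus\R\subset H$ is Lagrangian and is preserved by $\tau$. We apply Proposition~\ref{prop:slab} with a small rational $t$, chosen so that the image of every $\Phi_V$ contains $h^{-1}(I'')$. The forms $q^*\omega_t$ and $q^*\Omega_X$ are $\tau$-invariant, so $\Phi_V$ commutes with $\tau$. It descends to an embedding of $(T\times I')/\tau$ in $X_{\mathrm S}$ whose image contains $U$. This proves~(i).

If $V'$ is rational, the space of leaves in $T\times I'$ is $B\times I'$, where $B$ is the quotient of $E_\ii^2$ by the subtorus tangent to $V'$. The involution $\tau$ acts by $-1$ on the two-torus $B$ and trivially on $I'$. The quotient $B/\{\pm1\}$ is a sphere with four branch points. We obtain a calibrated torus fibration over $(B/\{\pm1\})\times I'$.

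Take $V'=\R p_1\oplus\R p_2$ with $p_1,p_2\in\Z[\ii]$ nonzero. The phase is $\arg(p_1p_2)$, and these phases are dense. For real linear functions $\ell_k$ on $\C$, the forms $\dd\ell_1(z_1)\wedge\dd\ell_2(z_2)\wedge\dd\ell_3(z_3)$ are $\Gamma$-invariant. They define cohomology classes on $A/\Gamma$, and hence on $X_{\mathrm S}$. Their periods on a general fiber determine the tensor $p_1\otimes p_2\in\C\otimes_\R\C$ up to a real factor. With $p_2=\bar p_1$, distinct lines $\R p_1$ thus give nonproportional fiber classes of phase zero. This proves~(ii).

Under a small deformation of the polarized threefold, the class $[q^*\omega]$ is unchanged and the pulled-back forms remain $\tau$-invariant. Proposition~\ref{prop:slab} still applies to the same planes $V$. The volume fraction of $U$ varies continuously, and the fiber classes do not change.
\end{proof}

\section{Coassociative fibrations}
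\label{sec:G2}

We use Joyce's example~\cite[Section~12.2]{JoyceBook}. The group $\Gamma\simeq(\Z/2)^3$ acts on $T^7=\R^7/\Z^7$, preserves $\varphi_0$, and has generators
\begin{equation*}
 \begin{aligned}
 g_1(x)&=(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\
 g_2(x)&=(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\
 g_3(x)&=(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7).
 \end{aligned}
\end{equation*}
Let $M\to T^7/\Gamma$ be the resolution by Eguchi--Hanson spaces. For small $t>0$, Joyce's construction~\cite[Sections~11.5 and~11.6]{JoyceBook} gives a torsion-free $G_2$-structure $\varphi_t$ on $M$ with holonomy $G_2$. It differs from an explicit glued structure by an exact form that tends to zero uniformly. Consequently, on each relatively compact open subset of the regular part of $T^7/\Gamma$, the form $\varphi_t-\varphi_0$ is exact for small $t$ and tends to zero uniformly. The volume of $M$ tends to that of $T^7/\Gamma$.

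The group $\Gamma$ permutes transitively the four slabs into which the hypersurfaces $x_7\in\frac14\Z$ divide $T^7$. The stabilizer of each slab is generated by the free involution
\begin{equation*}
 \tau=g_1g_2:x\longmapsto(x_1,-x_2,-x_3,-x_4,-x_5,x_6+\tfrac12,x_7).
\end{equation*}
For an interval $I\subset(0,\frac14)$, the manifold $N_I=(T^6\times I)/\tau$ is thus an open subset of the regular part of $T^7/\Gamma$, with volume fraction $4|I|$.

\begin{proof}[Proof of Theorem~\ref{thm:G2}]
We identify $\spn(e_2,\dots,e_5)$ with $\C^2$ by the coordinates $y_1=x_2+\ii x_5$ and $y_2=x_3+\ii x_4$. On $H=\{x_7=0\}$ we have
\begin{equation*}
 \varphi_0|_H=\dd x_1\wedge\re(\dd y_1\wedge\dd y_2)
              +\dd x_6\wedge\im(\dd y_1\wedge\dd y_2).
\end{equation*}
For each complex line $V'\subset\C^2$, the plane $V=\spn(e_1,e_6)\oplus V'$ is therefore coassociative. It is preserved by $\tau$. By Lemma~\ref{lem:regular}, the pairs $(\varphi_0,V)$ form a compact set $\Kc$ of regular pairs.

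Choose $I''\Subset I'\Subset I\Subset I^+\Subset(0,\frac14)$ with $4|I''|>1-\eta$. By Lemma~\ref{lem:smooth-convergence}, along a sequence $t\to0$ there are embeddings $f_t:N_I\to N_{I^+}\subset M$ that converge uniformly to the inclusion and satisfy $f_t^*\varphi_t\to\varphi_0$ smoothly. For small $t$ the map $f_t$ is homotopic to the inclusion, so $f_t^*\varphi_t-\varphi_0$ is exact.

We lift $f_t^*\varphi_t$ to $T^6\times I$ and apply Theorem~\ref{thm:main}. For one sufficiently small $t$ and all lines $V'$, this gives a $\tau$-equivariant embedding $\Phi_V$ of $T^6\times I'$ whose image contains $T^6\times I''$. The composition of $f_t$ with the induced map on $N_{I'}$ is an embedding in $M$. It takes the leaves of $V$ to submanifolds on which $\varphi_t$ vanishes, and these are coassociative. Its image contains $U=f_t(N_{I''})$, whose volume fraction tends to $4|I''|$.

If $V'$ is rational, the space of leaves in $T^6\times I'$ is $B\times I'$, where $B$ is a two-torus on which $\tau$ acts by $-1$. As in Section~\ref{sec:schoen}, we obtain a calibrated torus fibration. The forms $\dd x_{1256}$ and $\dd x_{1346}$ are $\Gamma$-invariant and define classes on $M$. For $V'=\C(1,r)$ with $r$ a positive integer, the ratio of their periods on a general fiber has absolute value $1/r^2$. These fiber classes are therefore pairwise nonproportional.
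\end{proof}

\appendix

\section{Composition in Sobolev spaces}

We use the maps $\phi_{u,c}$ and the radius $\rho_0$ of Section~\ref{sec:equation}.

\begin{lemma}\label{lem:composition}
Let $f$ be a smooth function on $T\times D$. The map $(u,c)\mapsto f\circ\phi_{u,c}$ is smooth from $\{\|u\|_{H^s}<\rho_0\}\times(T\times D')$ to $H^s(T)$. Its value is bounded by $C\|f\|_{C^s}$, and its first derivative is bounded by $C\|f\|_{C^{s+1}}$.
\end{lemma}

\begin{proof}
A derivative of order at most $s$ of $f\circ\phi_{u,c}$ is a sum of terms
\begin{equation*}
 (\partial^\nu f\circ\phi_{u,c})\,\partial^{\mu_1}u\cdots\partial^{\mu_r}u,
 \qquad |\nu|\leq s,\quad |\mu_1|+\dots+|\mu_r|\leq s,
\end{equation*}
where $r=0$ is allowed. For $r\geq1$, the Gagliardo--Nirenberg--Moser inequality~\cite[Chapter~13, Section~3]{Taylor} bounds the $L^2$ norm of the product of derivatives of $u$ by $C\|u\|_{C^0}^{r-1}\|u\|_{H^s}$. Hence $\|f\circ\phi_{u,c}\|_{H^s}\leq C\|f\|_{C^s}$.

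A variation of $(u,c)$ changes $\phi=\phi_{u,c}$ by a function $w\in H^s(T;\EE)$, the variation of $c$ being a constant. Taylor's formula gives
\begin{equation*}
 f(\phi+w)-f(\phi)-\dd f(\phi)w=\int_0^1(1-r)\,\nabla^2f(\phi+rw)(w,w)\,\dd r.
\end{equation*}
All these maps take values in a fixed compact subset of $T\times D$. By the first estimate and the algebra property, the right side is $O(\|w\|_{H^s}^2)$ in $H^s$. The derivative is therefore multiplication by $\dd f\circ\phi_{u,c}$, which gives the second bound. Applying the same argument to the derivatives of $f$ proves smoothness.
\end{proof}

\section{Smooth convergence of torsion-free structures}

\begin{lemma}\label{lem:smooth-convergence}
Let $N$ be a seven-manifold with a flat torsion-free $G_2$-structure $\varphi_0$, and let $N'\Subset N$ be open. Suppose that torsion-free $G_2$-structures $\varphi_i$ on $N$ converge uniformly to $\varphi_0$. After passing to a subsequence, there are embeddings $f_i:N'\to N$ converging uniformly to the inclusion such that $f_i^*\varphi_i\to\varphi_0$ in every $C^r$ norm.
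\end{lemma}

\begin{proof}
The metrics of the $\varphi_i$ are Ricci-flat and converge uniformly to a flat metric. On a neighborhood of $\overline{N'}$, the volume ratios of all balls below a fixed radius therefore tend to the Euclidean value. By Anderson's theorem~\cite{Anderson}, a Ricci bound and almost Euclidean volume ratios give a lower bound for the harmonic radius. The Einstein equation then bounds all derivatives of the metrics in harmonic coordinates.

The identity maps are Gromov--Hausdorff approximations. Cheeger--Gromov compactness thus gives a subsequence and embeddings $f_i$ of a neighborhood of $\overline{N'}$, converging uniformly to the inclusion, for which the pulled-back metrics converge smoothly to the flat one. The forms $f_i^*\varphi_i$ are parallel and have constant norm. So a further subsequence converges smoothly.

To identify the limit, we note that the maps $f_i$ are uniformly Lipschitz. Hence $f_i^*(\varphi_i-\varphi_0)\to0$ uniformly. By weak continuity of Jacobian minors, $f_i^*\varphi_0\to\varphi_0$ as distributions. The limit is therefore $\varphi_0$.
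\end{proof}

\end{document}
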